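\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\GL}[1]{\mathrm{GL}_{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cT}{\mathcal{T}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{\scshape The converse problem on GL(4) without Euler product}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We first prove that Weil's converse theorem has no analogue in degree four. Take any system of functional equations of degree four, one for each primitive Dirichlet character. The Dirichlet series whose twists are entire and satisfy the whole system form a space of infinite dimension, and their coefficients can be prescribed outside a set of arbitrarily small density. This holds at every level, including level one. As an application, the case $n=4$ of the conjecture of Cogdell and Piatetski-Shapiro on twists by characters becomes false if Euler factors are required at only finitely many primes. We then show that, when the level is large, there are solutions which satisfy the Ramanujan bound in mean square, and we determine the optimal exponent of growth.
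\\[1ex]
MSC: 11F66 (Primary), 11M41, 11F70
\end{abstract}

\tableofcontents

\section{Introduction}

A converse theorem recognizes the $L$-function of an automorphic form from its analytic properties. On $\GL2$ the basic results are due to Hecke \cite{hecke} and Weil \cite{weil}.

Consider the Dirichlet series $\sum a(n)n^{-s}$ that satisfy the functional equation of a cusp form of given weight and level $N$. Hecke found two kinds of behavior: the solutions form a space of finite dimension if $N\le 4$, and of infinite dimension if $N\geq 5$. Weil imposed in addition the functional equations of the twists
$$\sum_n a(n)\chi(n)n^{-s}$$
by primitive Dirichlet characters $\chi$. He proved that every solution then comes from a modular form, whatever the level. His theorem requires no Euler product. At certain small levels one may use Euler factors instead of twists, see \cite{conreyfarmer,farmerwilson}.

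The standard converse theorems in higher rank start from an Euler product, that is, from an irreducible admissible representation $\Pi=\otimes_v\Pi_v$ of $\GL n(\mathbb A_\Q)$. Twists by characters suffice for $n=3$ by Jacquet, Piatetski-Shapiro and Shalika \cite{jpss}. For $n\geq4$, Cogdell and Piatetski-Shapiro \cite{cps} use twists by cusp forms on $\GL m$ for all $m\le n-2$. They conjectured in \cite{cps} that twists by characters already force $\Pi$ to agree with an automorphic representation at almost all places. The first open case of the conjecture is $n=4$.

Much less is known without the Euler product. Booker \cite{booker} discusses its role and poses the problem of removing it on $\GL3$. He also points out that certain zeta functions of Shintani, such as those of binary cubic forms \cite{shintani}, have meromorphic twists with functional equations and are not attached to automorphic representations. These are the closest earlier examples known to us. They come with their own functional equations, so they leave the following question open. Does Weil's theorem hold on $\GL4$? In other words, if the twists of a Dirichlet series are entire and satisfy the functional equations of a representation of $\GL4$, must the series be a linear combination of automorphic $L$-functions?

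In this paper we show that the answer is no, for every choice of the functional equations. Suppose that for each primitive character $\chi$, of conductor $r$, we ask
\begin{equation}\label{intro_fe}
\Lambda(s,\chi)=N_\chi^{s/2}\prod_{j=1}^4\Gamma_\R(s+\mu_{\chi,j})\sum_{n=1}^\infty\frac{a(n)\chi(n)}{n^s}
\qquad\text{to satisfy}\qquad
\Lambda(s,\chi)=\epsilon_\chi\overline{\Lambda(1-\bar s,\chi)}
\end{equation}
and to be entire and bounded in vertical strips. Here $N_\chi\ge Nr^4$, and the root numbers $\epsilon_\chi$ are arbitrary. Theorem \ref{main} produces a space of infinite dimension of solutions with
\begin{equation}\label{intro_growth}
\sum_{n=1}^\infty |a(n)|^2n^{-2\sigma}<\infty,\qquad\text{provided that }\ \sigma\sqrt N\ \text{ is large}.
\end{equation}
There are two regimes in which this condition is met.

In the first regime the level is arbitrary and $\sigma$ is large. In contrast with Hecke's theorem, therefore, no level is small enough to make the dimension finite. We can prescribe $a(n)$ for all $n$ outside a set of arbitrarily small density, and we can impose Euler factors at any finite set of primes. The consequence for the conjecture of \cite{cps} is Theorem \ref{application}.

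In the second regime $\sigma$ is fixed and the level is large. For tempered gamma factors, Theorem \ref{largelevel} allows every $\sigma>\frac14$ in \eqref{intro_growth}. In particular the series may be taken to converge absolutely for $\Re s>1$. The same theorem shows that no $\sigma<\frac14$ is possible.

A heuristic count shows why degree four is delicate. In degree $d$, the functional equation of the twist by $\chi(n)n^{it}$ expresses the coefficients with $n\asymp X$ through earlier ones when $(r(1+|t|))^d\ll X^2$. This amounts to about $X^{4/d}$ conditions on about $X$ unknowns. For $d=4$ the two numbers have the same order, and an argument that loses a factor $\log X$ gives nothing. Our proof has two ingredients which avoid any such loss. The first is a two-sided large sieve inequality, obtained by viewing the Farey fractions near a real number as primitive vectors of a plane lattice (Lemma \ref{farey}). The second is an estimate for the gamma factors which is uniform in $\sigma$ (Lemma \ref{gamma}). It shows that the archimedean conductor behaves like $(\sigma+|t|)^4$, so that a large exponent of growth can take the place of a large level.

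The general plan is borrowed from the work of Kulikov, Nazarov and Sodin \cite{kns} on Fourier uniqueness pairs. They compare a sum over a discrete set with a Sobolev norm, and obtain an abundance of summation formulas by duality. They treat a single Fourier transform by means of the Poincar\'e--Wirtinger inequality, whereas we must treat infinitely many transforms at once, coupled through the characters.

We do not settle the conjecture of \cite{cps} itself for $n=4$. Our exponent $\sigma$ grows with the set of primes at which Euler factors are imposed, so we cannot pass to a full Euler product. What the results show is that a proof of the conjecture has to use the Euler factors at infinitely many primes.

\section{The first regime}

\subsection{Background on functional equations}\label{background}

We write $e(x)=\exp(2\pi ix)$, $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$ and $\hat f(\beta)=\int_\R f(x)e(-\beta x)\dd x$.

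Fix $B\ge1$, $0\le\theta<\frac12$ and a finite set $S$ of primes, possibly empty. Put
$$D=\prod_{p\in S}p,\qquad \cN=\{n\ge1:(n,D)=1\}.$$
Let $N>0$. A \emph{system of degree four and level at least $N$} consists of a set $\cX$ of primitive Dirichlet characters, which may be the set of all of them, together with the following data. For each $\chi\in\cX$, of conductor $r_\chi$, we are given a real number $N_\chi$ and complex numbers $\epsilon_\chi$, $\mu_{\chi,j}$, $\alpha_{\chi,p,j}$, where $1\le j\le4$ and $p\in S$, such that
\begin{equation}\label{data}
N_\chi\ge Nr_\chi^4,\qquad|\epsilon_\chi|=1,\qquad|\mu_{\chi,j}|\le B,\qquad\Re\mu_{\chi,j}\ge-\theta,\qquad|\alpha_{\chi,p,j}|\le p^\theta.
\end{equation}
Define
$$G_\chi(s):=N_\chi^{s/2}\prod_{j=1}^4\Gamma_\R(s+\mu_{\chi,j})\prod_{p\in S}\prod_{j=1}^4\left(1-\alpha_{\chi,p,j}p^{-s}\right)^{-1}.$$
This function is holomorphic for $\Re s>\theta$, and its reciprocal is entire.

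A sequence $a:\cN\to\C$ of polynomial growth is a \emph{solution} of the system if, for every $\chi\in\cX$, the function
$$\Lambda(s,a,\chi):=G_\chi(s)\sum_{n\in\cN}\frac{a(n)\chi(n)}{n^s}$$
continues to an entire function, is bounded in vertical strips, and satisfies
\begin{equation}\label{fe}
\Lambda(s,a,\chi)=\epsilon_\chi\overline{\Lambda(1-\bar s,a,\chi)}.
\end{equation}
The solutions form a real vector space. For $S=\emptyset$ this is the problem \eqref{intro_fe}. For a sequence $a$ defined on a subset of $\cN$ we put
$$\|a\|_\sigma^2:=\sum_n|a(n)|^2n^{-2\sigma}.$$
If $\|a\|_\sigma<\infty$, then the Dirichlet series of $a$ converges absolutely for $\Re s>\sigma+\frac12$.

For the rest of this section we fix $\sigma_0>\max(\frac14,\theta)$ and a positive multiple $K$ of $D$. Choose $\kappa$ and $\eta>0$, in terms of $\sigma_0$ and $\theta$, such that
\begin{equation}\label{kappa}
1<\kappa\le\min(2,4\sigma_0),\qquad \theta+\eta\le\min\left(\tfrac12,\ \sigma_0+\tfrac{1-\kappa}2\right).
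\end{equation}
We let $\sigma\ge\sigma_0$ and abbreviate
$$c:=\sigma+\tfrac12,\qquad\tau:=(N\sigma^2)^{-1/4}.$$
Unless stated otherwise, implied constants in this section depend only on $B$, $\theta$, $S$, $\sigma_0$ and $K$. They do not depend on $\sigma$, $N$ or $\chi$.

\subsection{Test functions}

Let $\cT$ be the space of entire functions $\Phi$ such that $\Phi(s)\exp((\Im s)^2/2)$ is bounded in every vertical strip. Define $\Phi^*(s):=\overline{\Phi(1-\bar s)}$ and
$$\cT_0:=\{\Phi\in\cT:\Phi^*=\Phi\}.$$
For each $\chi\in\cX$ choose $\omega_\chi$ with $\omega_\chi^2\epsilon_\chi=1$. For $\Phi\in\cT_0$ and $x>0$ define
\begin{equation}\label{defW}
W_{\chi,\Phi}(x):=\frac{i\omega_\chi}{2\pi i}\int_{(c)}G_\chi(s)\Phi(s)x^{-s}\dd s.
\end{equation}
The contour can be moved anywhere in $\Re s>\theta$. Hence $W_{\chi,\Phi}$ is smooth and decays rapidly as $x\to\infty$.

\begin{lemma}\label{criterion}
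Let $\|a\|_\sigma<\infty$. Suppose that
\begin{equation}\label{orth}
\Re\sum_{n\in\cN}a(n)\chi(n)W_{\chi,\Phi}(n)=0
\end{equation}
for all $\chi\in\cX$ and $\Phi\in\cT_0$. Then $a$ is a solution.
\end{lemma}

\begin{proof}
Fix $\chi$ and drop it from the notation. For $\Phi\in\cT$ put
$$I(\Phi):=\frac1{2\pi i}\int_{(c+1)}\Lambda(s,a,\chi)\Phi(s)\dd s.$$
By \eqref{orth}, the number $\omega I(\Phi)$ is real for $\Phi\in\cT_0$. Every $\Phi\in\cT$ can be written as $\Phi_1+i\Phi_2$ with $\Phi_1,\Phi_2\in\cT_0$, and then $\Phi^*=\Phi_1-i\Phi_2$. It follows that $I(\Phi)=\epsilon\,\overline{I(\Phi^*)}$.

For $y>0$ take $\Phi_y(s)=\exp((s-\frac12)^2)y^{1/2-s}$, so that $\Phi_y^*=\Phi_{1/y}$. The function $\vartheta(y):=I(\Phi_y)$ satisfies $\vartheta(y)=\epsilon\,\overline{\vartheta(1/y)}$. Moving the contour to the right shows that it decays rapidly as $y\to\infty$, and therefore also as $y\to0$. So
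$$M(s):=\int_0^\infty\vartheta(y)y^{s-1/2}\frac{\dd y}y$$
is entire and bounded in vertical strips, and $M(s)=\epsilon\,\overline{M(1-\bar s)}$. By Mellin inversion,
$$M(s)=\Lambda(s,a,\chi)\exp((s-\tfrac12)^2)\qquad\text{for }\Re s>c.$$
This gives the continuation of $\Lambda(s,a,\chi)$, the equation \eqref{fe}, and growth at most like $\exp((\Im s)^2)$ in each vertical strip. Finally, $\Lambda(s,a,\chi)$ is bounded on every line $\Re s=x>c$, and by \eqref{fe} on the line $\Re s=1-x$. The Phragm\'en--Lindel\"of principle shows that it is bounded between them.
\end{proof}

\subsection{The sum over the integers}

We write $q(\rho)$ for the denominator of $\rho\in\Q/\Z$.

\begin{lemma}\label{farey}
Let $Q>0$. Let $f_\rho\in C_c^\infty(\R)$ for $\rho\in\Q/\Z$, all but finitely many of them zero. Put
$$g(n)=\sum_\rho f_\rho(n)e(\rho n),\qquad V^2=\sum_\rho\int_\R|f_\rho(x)|^2\dd x,$$
$$E^2=\sum_\rho\int_\R|\hat f_\rho(\beta)|^2\left(\frac{q(\rho)}Q+q(\rho)Q|\beta|\right)^{2\kappa}\dd\beta.$$
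Then we have
\begin{equation}\label{farey1}
\Big(\sum_{n\in\Z}|g(n)|^2\Big)^{1/2}=V+O(E)
\end{equation}
and
\begin{equation}\label{farey2}
\sup_{n\in\Z}|g(n)|^2\ll\tau^2\left(V^2+\tau^{-2\kappa}E^2\right).
\end{equation}
The implied constants depend only on $\kappa$.
\end{lemma}

\begin{proof}
Regard $f_\rho$ as a periodic function of $\rho\in\Q$. Poisson summation gives
\begin{equation}\label{poisson}
\sum_{n\in\Z}g(n)e(-n\alpha)=\sum_{\rho\in\Q}\hat f_\rho(\alpha-\rho).
\end{equation}
Fix $\alpha\in\R$. To a reduced fraction $\rho=m/q$ with $q\geq 1$ we attach the vector $(q/Q,\,Q(q\alpha-m))$ and its length
$$\ell(\rho):=q/Q+Q|q\alpha-m|.$$
These vectors are pairwise non-proportional and belong to a lattice of covolume $1$. The determinant of two of them has absolute value at least $1$, so $\ell(\rho)\ell(\rho')\ge1$ for $\rho\ne\rho'$. Hence at most one $\rho$ has $\ell(\rho)<1$.

The vectors with $\ell(\rho)\le Y$ lie in the triangle $\{(u,v):u\ge0,\ u+|v|\le Y\}$, whose area is $Y^2$. Order them by slope. Consecutive vectors span, with the origin, triangles of area at least $\frac12$ with disjoint interiors. So there are at most $1+2Y^2$ such vectors. Since $\kappa>1$, we get
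\begin{equation}\label{epstein}
\sum_{\ell(\rho)\ge1}\ell(\rho)^{-2\kappa}\ll1,
\end{equation}
uniformly in $\alpha$ and $Q$.

Write the right side of \eqref{poisson} as $g_0(\alpha)+g_1(\alpha)$, where $g_0$ consists of the term with $\ell(\rho)<1$ if there is one. By \eqref{epstein} and the Cauchy--Schwarz inequality,
$$\int_0^1|g_1(\alpha)|^2\dd\alpha\ll\int_0^1\sum_{\rho\in\Q}\ell(\rho)^{2\kappa}|\hat f_\rho(\alpha-\rho)|^2\dd\alpha=E^2.$$
Because $g_0$ has at most one term, we also have
$$0\le V^2-\int_0^1|g_0(\alpha)|^2\dd\alpha=\int_0^1\sum_{\ell(\rho)\ge1}|\hat f_\rho(\alpha-\rho)|^2\dd\alpha\le E^2.$$
Parseval's identity now gives \eqref{farey1}.

For \eqref{farey2} we start from $|g(n)|\le\sum_{\rho\in\Q/\Z}\int|\hat f_\rho(\beta)|\dd\beta$. By the Cauchy--Schwarz inequality, $|g(n)|^2$ is at most $V^2+\tau^{-2\kappa}E^2$ times
$$\sum_{q\ge1}\varphi(q)\int_\R\frac{\dd\beta}{1+\tau^{-2\kappa}(q/Q+qQ|\beta|)^{2\kappa}}
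\le\frac1Q\sum_{q\ge1}\int_\R\frac{\dd v}{1+\tau^{-2\kappa}(q/Q+|v|)^{2\kappa}}.$$
The last summand decreases with $q$. So the expression is at most
\[
\int_0^\infty\int_\R\frac{\dd v\dd u}{1+\tau^{-2\kappa}(u+|v|)^{2\kappa}}\ll\tau^2.\qedhere
\]
\end{proof}

We will apply this lemma to Dirichlet characters. Let $k$ be a positive divisor of $K$ and let $\chi$ be primitive. The function $\chi(n)\mathbf 1_{(n,k)=1}$ has period $kr_\chi$, so it has an expansion
\begin{equation}\label{gauss}
\chi(n)\mathbf 1_{(n,k)=1}=\sum_{\rho\in\Q/\Z}\gamma_\chi(\rho)e(\rho n),
\end{equation}
in which $\gamma_\chi(\rho)=0$ unless $q(\rho)\mid kr_\chi$. Define
$$d_k(\chi):=\prod_{p\mid kr_\chi}\left(1-\frac1p\right).$$

\begin{lemma}\label{orthogonality}
Let $z_\chi\in\C$ be given for finitely many primitive characters $\chi$. Then
$$\sum_\rho\Big|\sum_\chi\gamma_\chi(\rho)z_\chi\Big|^2=\sum_\chi d_k(\chi)|z_\chi|^2,\qquad
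\sum_\rho q(\rho)^{2\kappa}\Big|\sum_\chi\gamma_\chi(\rho)z_\chi\Big|^2\le\sum_\chi d_k(\chi)(kr_\chi)^{2\kappa}|z_\chi|^2.$$
\end{lemma}

\begin{proof}
Parseval's identity gives $\sum_\rho|\gamma_\chi(\rho)|^2=d_k(\chi)$. So it suffices to show that
\begin{equation}\label{cross}
\sum_{q(\rho)=q}\gamma_\chi(\rho)\overline{\gamma_{\chi'}(\rho)}=0
\end{equation}
for $\chi\ne\chi'$ and every $q$. As the characters are primitive and distinct, there is an integer $u$ prime to $qkr_\chi r_{\chi'}$ with $\chi(u)\ne\chi'(u)$. Replacing $n$ by $un$ in \eqref{gauss} shows that $\gamma_\chi(u\rho)=\bar\chi(u)\gamma_\chi(\rho)$, and likewise for $\chi'$. The substitution $\rho\mapsto u\rho$ therefore multiplies the left side of \eqref{cross} by $\bar\chi(u)\chi'(u)\ne1$.
\end{proof}

\subsection{Gamma factors}

We will use the $L^2$ form of the three lines theorem. If $H\not\equiv0$ is holomorphic on a closed vertical strip and decays rapidly there, then $\log\int_\R|H(x+it)|^2\dd t$ is a convex function of $x$. This follows from Plancherel's theorem and H\"older's inequality.

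\begin{lemma}\label{gamma}
Let $\chi\in\cX$, $\Phi\in\cT_0$ and $F=G_\chi\Phi$. For $\theta<x\le c$ define
$$J(x):=\int_\R|F(x+it)|^2\left(N_\chi(\sigma+|t|)^4\right)^{c-x}\dd t.$$
Then $J(c-\frac\kappa2)\ll J(c)$.
\end{lemma}

\begin{proof}
We first prove an estimate which loses a factor $\exp(O(\sigma))$, and then remove the loss by interpolation.

For $\Re z\ge\eta/2$, Stirling's formula and the inequality $0\le|\Im z|(\frac\pi2-|\arg z|)\le\Re z$ give
$$\log|\Gamma(z)|=(\Re z-\tfrac12)\log|z|-\tfrac\pi2|\Im z|+O(1+\Re z).$$
Let $\theta+\eta\le x\le c$ and take $z=(x+it+\mu_{\chi,j})/2$. Then $|z|\asymp1+x+|t|$. Moreover
$$(1+x)\left|\log\frac{1+x+|t|}{\sigma+|t|}\right|\le(1+x)\left|\log\frac{1+x}\sigma\right|\ll\sigma,$$
because $1+x\ll\sigma$. The Euler factors at $S$ are $\asymp1$ in this region. With $\nu=\frac12\sum_j\Re\mu_{\chi,j}-2$ we obtain
\begin{equation}\label{stirling}
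|G_\chi(x+it)|=\exp(O(\sigma))\,N_\chi^{x/2}(\sigma+|t|)^{2x+\nu}\exp(-\pi|t|)\qquad(\theta+\eta\le x\le c).
\end{equation}

Put $T(z)=4\sigma^2-z^2$. For $z=u+it$ with $|u|\le\sigma$ we have $\Re T(z)\ge3\sigma^2+t^2$ and $\Im T(z)=-2ut$. Hence
\begin{equation}\label{T}
|T(z)|\asymp(\sigma+|t|)^2,\qquad|t\arg T(z)|\le2|u|.
\end{equation}
In the same strip, $\cos(\pi z/4\sigma)$ has positive real part and modulus $\asymp\exp(\pi|t|/4\sigma)$. Using principal branches, define
$$H(s):=\Phi(s)\,T(s-\tfrac12)^{c+\nu/2}\left(\cos\frac{\pi(s-\frac12)}{4\sigma}\right)^{-4\sigma}\qquad(1-c\le\Re s\le c).$$
This function is holomorphic and decays rapidly. By \eqref{stirling} and \eqref{T},
$$J(x)=\exp(O(\sigma))\,N_\chi^c\int_\R|H(x+it)|^2\dd t\qquad\text{for }\max(1-c,\theta+\eta)\le x\le c.$$
Since $\Phi^*=\Phi$, we have $|H(1-c+it)|=|H(c+it)|$. The three lines theorem therefore gives
\begin{equation}\label{crude}
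J(x)\le\exp(O(\sigma))\,J(c)\qquad\text{for }\max(1-c,\theta+\eta)\le x\le c.
\end{equation}
By \eqref{kappa}, both $x=c-\frac\kappa2$ and $x=\frac12$ lie in this range. In particular the lemma is proved if $\sigma\le1$.

Now let $\sigma>1$. Define
$$Z(s):=F(s)\,N_\chi^{(c-s)/2}\,T(s-c)^{c-s}\qquad(\tfrac12\le\Re s\le c).$$
For $s=x+it$ we have $|T(s-c)^{c-s}|=|T(s-c)|^{c-x}\exp(t\arg T(s-c))$. So \eqref{T} gives
$$\int_\R|Z(x+it)|^2\dd t=\exp(O(c-x))\,J(x).$$
Put $\lambda=\kappa/(2\sigma)<1$, so that $c-\frac\kappa2=(1-\lambda)c+\frac\lambda2$. We apply the three lines theorem to $Z$ and use \eqref{crude} at $x=\frac12$. Because $\lambda\sigma\le1$, the result is
\[
J(c-\tfrac\kappa2)\ll J(c)^{1-\lambda}\left(\exp(O(\sigma))\,J(c)\right)^\lambda\ll J(c).\qedhere
\]
\end{proof}

We next put this estimate in the form required by Lemma \ref{farey}. In the rest of this section, sums over $X$ run through the numbers $2^j$ with $j\in\Z$. Fix a real function $\psi\in C_c^\infty((\frac12,2))$ with $\sum_X\psi(x/X)^2=1$ for $x>0$, and define
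$$Q_X:=\sqrt{X/\sigma}.$$

\begin{lemma}\label{local}
Let $\chi\in\cX$ and $\Phi\in\cT_0$. Put $w(x)=x^\sigma W_{\chi,\Phi}(x)$ and $f_X(x)=\psi(x/X)w(x)$. Then $w\in L^2(0,\infty)$, and
$$\sum_X\int_\R|\hat f_X(\beta)|^2\left(\frac{r_\chi}{Q_X}+r_\chi Q_X|\beta|\right)^{2\kappa}\dd\beta\ll\tau^{2\kappa}\int_0^\infty|w(x)|^2\dd x.$$
\end{lemma}

\begin{proof}
We keep the notation of Lemma \ref{gamma}. Plancherel's theorem gives $\int_0^\infty|w|^2\dd x=J(c)/2\pi$. Moving the contour in \eqref{defW} to $\Re s=c-\frac\kappa2$, we find
$$w(x)=x^{(\kappa-1)/2}h(\log x),\qquad h(u):=\frac{i\omega_\chi}{2\pi}\int_\R F(c-\tfrac\kappa2+it)\exp(-itu)\dd t.$$
Put $h_X(y)=\psi(y)y^{(\kappa-1)/2}h(\log Xy)$. Then $\hat f_X(\beta)=X^{(\kappa+1)/2}\hat h_X(X\beta)$. We also have
$$\frac1{Q_X}+Q_X|\beta|=\frac{\sigma+X|\beta|}{\sqrt{\sigma X}}.$$
Hence the sum to be estimated equals
\begin{equation}\label{rescaled}
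r_\chi^{2\kappa}\sigma^{-\kappa}\sum_X\int_\R|\hat h_X(\xi)|^2(\sigma+|\xi|)^{2\kappa}\dd\xi.
\end{equation}

Let $H^j$ denote the Sobolev space of order $j$ on $\R$. By the chain rule and the bounded overlap of the intervals $(X/2,2X)$, the linear map $h\mapsto(h_X)_X$ is bounded from $H^j$ to $\ell^2(H^j)$ for $j=0$ and $j=2$. By interpolation it is bounded for $j=\kappa$. Thus the sum over $X$ in \eqref{rescaled} is
$$\ll\sigma^{2\kappa}\|h\|_{L^2}^2+\|h\|_{H^\kappa}^2\ll\int_\R|F(c-\tfrac\kappa2+it)|^2(\sigma+|t|)^{2\kappa}\dd t=N_\chi^{-\kappa/2}J(c-\tfrac\kappa2).$$
We conclude by Lemma \ref{gamma}, since $r_\chi^{2\kappa}\sigma^{-\kappa}N_\chi^{-\kappa/2}\le\tau^{2\kappa}$ by \eqref{data}.
\end{proof}

We can now treat all the characters at once.

\begin{proposition}\label{sieve}
Let $\Phi_\chi\in\cT_0$ for $\chi\in\cX$, all but finitely many of them zero, and let $k\mid K$. Put
\begin{equation}\label{defg}
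w_\chi(x)=x^\sigma W_{\chi,\Phi_\chi}(x),\qquad g(n)=\sum_\chi\chi(n)w_\chi(n),\qquad V_k^2=\sum_\chi d_k(\chi)\int_0^\infty|w_\chi(x)|^2\dd x.
\end{equation}
Then we have
\begin{equation}\label{sieve1}
\Big(\sum_{n\ge1,\ (n,k)=1}|g(n)|^2\Big)^{1/2}=(1+O(\tau^\kappa))V_k
\end{equation}
and
\begin{equation}\label{sieve2}
\sum_X\ \sup_{n\geq 1,\ (n,k)=1}|\psi(n/X)g(n)|^2\ll\tau^2V_k^2.
\end{equation}
\end{proposition}

\begin{proof}
For each $X$ we apply Lemma \ref{farey} with $Q=Q_X$ and
$$f_\rho(x)=\sum_\chi\gamma_\chi(\rho)\psi(x/X)w_\chi(x).$$
By \eqref{gauss}, the sequence in that lemma is $\psi(n/X)g(n)\mathbf 1_{(n,k)=1}$ for $n\geq1$, and zero for $n\le 0$. Denote the quantities $V$ and $E$ of that lemma by $V(X)$ and $E(X)$.

The identity in Lemma \ref{orthogonality} gives $\sum_XV(X)^2=V_k^2$. The inequality in Lemma \ref{orthogonality}, applied to the Fourier transforms and followed by Lemma \ref{local}, gives
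$$\sum_XE(X)^2\ll\tau^{2\kappa}V_k^2.$$
Now \eqref{sieve1} follows from \eqref{farey1} and the triangle inequality in $\ell^2$ over $X$. Summing \eqref{farey2} over $X$ gives \eqref{sieve2}.
\end{proof}

\subsection{The theorem}

\begin{theorem}\label{main}
Let $B$, $\theta$, $S$ be as in Section \ref{background}. Let $\sigma_0>\max(\frac14,\theta)$ and let $K$ be a positive multiple of $D$. There is a constant $C=C(B,\theta,S,\sigma_0,K)$ with the following property.

Consider a system of degree four and level at least $N$. Let $\sigma\ge\sigma_0$ and $A\ge1$ satisfy
$$\sigma\sqrt N\ge CA.$$
Let $\cA\subset\cN$ be a set such that every interval $[x,2x]$ contains at most $A$ elements of $\cA$ that are prime to $K$. Then every sequence $b:\cA\to\C$ with $\|b\|_\sigma<\infty$ extends to a solution $a:\cN\to\C$ with
$$\|a\|_\sigma\le\frac{4K}{\varphi(K)}\|b\|_\sigma.$$
In particular, the solutions of every system of degree four form a space of infinite dimension.
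\end{theorem}

\begin{proof}
Let $g$ be a sequence of the form \eqref{defg}. The support of $\psi(\cdot/X)$ contains at most $2A$ elements of $\cA$ that are prime to $K$. So \eqref{sieve2} gives
$$\sum_{n\in\cA,\ (n,K)=1}|g(n)|^2\ll A\tau^2V_K^2.$$
By hypothesis $\tau^2\le A\tau^2\le1/C$. We use \eqref{sieve1} with $k=K$ and with $k=D$. For $C$ large enough we get
$$\sum_{n\in\cN\setminus\cA}|g(n)|^2\ge\sum_{n\notin\cA,\ (n,K)=1}|g(n)|^2\ge\tfrac12V_K^2,\qquad\sum_{n\in\cN}|g(n)|^2\le2V_D^2.$$
We also have $d_K(\chi)\ge d_D(\chi)\varphi(K)/K$ for every $\chi$. Therefore
\begin{equation}\label{angle}
\sum_{n\in\cA}|g(n)|^2\le(1-\delta)\sum_{n\in\cN}|g(n)|^2,\qquad\delta:=\frac{\varphi(K)}{4K}.
\end{equation}

Regard $\ell^2(\cN)$ as a real Hilbert space with the inner product $\Re\sum_n u(n)\overline{v(n)}$. The restrictions to $\cN$ of the sequences $\bar g$, with $g$ as in \eqref{defg}, form a real subspace. Let $\mathsf P$ be the orthogonal projection onto its closure. Let $\mathsf R$ be multiplication by the indicator function of $\cA$, which is also an orthogonal projection. By \eqref{angle},
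$$\|\mathsf{RPR}\|=\|\mathsf{RP}\|^2\le1-\delta.$$

Put $v(n)=b(n)n^{-\sigma}$ for $n\in\cA$, and $v(n)=0$ otherwise. Define
$$u:=\sum_{j\ge0}(\mathsf{RPR})^jv,\qquad y:=u-\mathsf Pu.$$
Then $\mathsf Ru=u$ and $\|y\|\le\|u\|\le\delta^{-1}\|v\|$. Moreover
$$\mathsf Ry=u-\mathsf{RPR}u=v,\qquad\mathsf Py=0.$$
Let $a(n)=n^\sigma y(n)$. The first equation says that $a$ extends $b$. The second implies \eqref{orth} for all $\chi$ and $\Phi$. By Lemma \ref{criterion}, $a$ is a solution.

For the last assertion take $A=1$ and $\sigma$ large, and let $\cA$ be an infinite subset of $\cN$ in which each element is more than twice the preceding one.
\end{proof}

\begin{remark}
The set $\cA$ may contain all $n\in\cN$ with $(n,K)>1$, and $\varphi(K)/K$ can be arbitrarily small. So any sequence of polynomial growth becomes a solution of any given system after it has been changed on a set of arbitrarily small density.
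\end{remark}

\section{Application}

Let $\Pi=\otimes_v\Pi_v$ be an irreducible admissible representation of $\GL4(\mathbb A_\Q)$ whose central character is trivial on $\Q^\times$. Assume that every $\Pi_v$ is unitary and generic. For example, $\Pi$ may be a unitary cuspidal representation, but we do not assume that it is automorphic. Let $S$ be a finite set of primes containing those at which $\Pi$ is ramified, and write
$$\prod_{p\notin S}L(s,\Pi_p)=\sum_{n\in\cN}\frac{\lambda_\Pi(n)}{n^s}.$$

We recall three facts from the local theory. For the first two see \cite[Section 2 and Appendix]{rudnicksarnak}.
\begin{enumerate}
\item[(i)] Each $\Pi_v$ is induced from discrete series representations twisted by powers $|\det|^{t_i}$, with $t_i$ real and $|t_i|<\frac12$. Consequently $L(s,\Pi_v\times\chi_v)$ is holomorphic for $\Re s>\max_i|t_i|$, for every unitary character $\chi_v$. In particular $\lambda_\Pi$ has polynomial growth.
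\item[(ii)] For a primitive Dirichlet character $\chi$ we have $L(s,\tilde\Pi_v\times\bar\chi_v)=\overline{L(\bar s,\Pi_v\times\chi_v)}$ and $\epsilon(s,\Pi\times\chi)=\epsilon_\chi N_\chi^{1/2-s}$. Here $|\epsilon_\chi|=1$, and $N_\chi$ is the conductor of $\Pi\times\chi$.
\item[(iii)] If $\chi_p$ has conductor $p^m$, then $\Pi_p\times\chi_p$ has conductor $p^{4m}$ as soon as $m\ge m_p$, where $m_p$ depends only on $\Pi_p$. One can take $m_p=0$ when $\Pi_p$ is unramified. In general this follows from the stability of $\epsilon$-factors under highly ramified twists, due to Jacquet and Shalika \cite{jacquetshalika}.
\end{enumerate}

\begin{theorem}\label{application}
Let $\Pi$ and $S$ be as above and let $M\ge1$ be an integer. There is a sequence $a:\cN\to\C$ of polynomial growth with the following properties.
\begin{enumerate}
\item[(a)] For every primitive Dirichlet character $\chi$, the function
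$$\mathcal L(s,\chi):=\prod_{v\in S\cup\{\infty\}}L(s,\Pi_v\times\chi_v)\sum_{n\in\cN}\frac{a(n)\chi(n)}{n^s}$$
is entire and bounded in vertical strips, and
$$\mathcal L(s,\chi)=\epsilon(s,\Pi\times\chi)\,\overline{\mathcal L(1-\bar s,\chi)}.$$
\item[(b)] We have $a(1)=1$, and $a(n)=\lambda_\Pi(n)$ whenever $n\in\cN$ has a prime factor $p\le M$.
\item[(c)] The Dirichlet series $\prod_{p\in S}L(s,\Pi_p)\sum_{n\in\cN}a(n)n^{-s}$ is not a finite linear combination of standard $L$-functions of automorphic representations of groups $\GL m(\mathbb A_\Q)$. This remains true if, in each of those $L$-functions, finitely many Euler factors are replaced by reciprocals of arbitrary polynomials in $p^{-s}$ with constant term $1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\cX$ be the set of all primitive characters. There are only two possible archimedean factors $L(s,\Pi_\infty\times\chi_\infty)$, and each is a product of four functions $\Gamma_\R(s+\mu)$. By (i), (ii) and (iii), the numbers $\epsilon_\chi$ and the functions
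$$G_\chi(s)=N_\chi^{s/2}\prod_{v\in S\cup\{\infty\}}L(s,\Pi_v\times\chi_v)$$
form a system of degree four and level at least $N=\prod_{p\in S}p^{-4m_p}$, for suitable $B$ and $\theta$. Property (a) says exactly that $a$ is a solution of this system.

Put $K=D\cdot M!$ and $n_j=1+4^jK$ for $j\ge1$. The set
$$\cA=\{n\in\cN:(n,K)>1\}\cup\{1,n_1,n_2,\dots\}$$
is admissible in Theorem \ref{main} with $A=1$. Let $z_1,z_2,\dots$ be points of the unit disc. Define $b(n_j)=z_j$, and $b(n)=\lambda_\Pi(n)$ for the other $n\in\cA$. For $\sigma$ large, Theorem \ref{main} extends $b$ to a sequence $a$ with the properties (a) and (b).

It remains to choose the $z_j$ so that (c) holds. Every automorphic representation of $\GL m(\mathbb A_\Q)$ is a constituent of a representation induced from cuspidal data \cite{langlands}. So at almost all primes its $L$-function agrees with a product $\prod_iL(s+s_i,\pi_i)$, where $s_i\in\C$ and each $\pi_i$ is cuspidal with central character of finite order. There are countably many such $\pi_i$.

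A linear combination of the kind described in (c) is therefore specified by a choice from a countable set, together with finitely many complex parameters. The parameters are the shifts $s_i$, the coefficients of the exceptional polynomials, and the coefficients of the combination. Each Dirichlet coefficient is a holomorphic function of them. If there are $d$ parameters, the vectors formed by the coefficients at $n_1,\dots,n_{d+1}$ lie in a set of measure zero in $\C^{d+1}$.

The coefficient at $n_j$ of the series in (c) is $z_j$. Hence (c) holds almost surely when the $z_j$ are chosen independently and uniformly from the unit disc.
\end{proof}

\begin{remark}
Property (a) is the analytic hypothesis of the conjecture in \cite{cps} for $n=4$, including the twists that are ramified at the bad primes. The only thing omitted is the multiplicativity of $a$ outside $S$, and $S$ can be any sufficiently large finite set.
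\end{remark}

\section{The second regime}

We now fix the exponent of growth and let the level be large. The basic example is the formulation used by Weil. There $N$ is a positive integer, $S$ is empty, $\cX$ consists of the primitive characters of conductor prime to $N$, and $N_\chi=Nr_\chi^4$. The functional equations expected of an abelian surface over $\Q$ of conductor $N$ have this form, with $(\mu_{\chi,j})_j=(\frac12,\frac12,\frac32,\frac32)$ and $\theta=0$.

\begin{theorem}\label{largelevel}
Let $B$, $\theta$, $S$ be as in Section \ref{background}.
\begin{enumerate}
\item[(a)] For every $\sigma>\max(\frac14,\theta)$ there is a constant $C_1=C_1(B,\theta,S,\sigma)$ with the following property. Consider a system of degree four and level at least $N\ge C_1^2$, and prescribe arbitrary values $a(n)$ for the $n\in\cN$ with $n\le\sqrt N/C_1$. Then the solutions that take these values and have $\|a\|_\sigma<\infty$ form a real affine space of infinite dimension.
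\item[(b)] Suppose that $\cX$ contains all primitive characters of sufficiently large prime conductor, and that $N_\chi\asymp r_\chi^4$ for these characters. If $\sigma<\frac14$, then the only solution with $\|a\|_\sigma<\infty$ is $a=0$.
\end{enumerate}
\end{theorem}

Since $\theta<\frac12$, one may always take $\sigma<\frac12$ in (a). The solutions then satisfy $\sum_{n\le x}|a(n)|^2=o(x)$, and their Dirichlet series converge absolutely for $\Re s\ge1$. We make no claim about the pointwise Ramanujan bound.

\begin{proof}
For (a) we apply Theorem \ref{main} with $\sigma_0=\sigma$, $K=D$ and $A=2\sqrt N/C_1$, where $C_1=2C/\sigma$. Let $\cA$ consist of the $n\in\cN$ with $n\le\sqrt N/C_1$ and of the numbers $1+4^jD$ with $j\geq1$. Every interval $[x,2x]$ contains at most $\sqrt N/C_1+1\le A$ of these. So the given initial values can be combined with arbitrary values at any finite number of the remaining points of $\cA$. This proves (a).

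For (b) we may assume $0\le\sigma<\frac14$. Implied constants may now depend on the system and on $a$. Suppose that $a$ is a solution with $\|a\|_\sigma<\infty$ and $a(n_0)\ne0$. Choose $U\in C_c^\infty((n_0-\frac12,n_0+\frac12))$ with $U(n_0)=1$, and let $\tilde U$ be its Mellin transform. Let $R$ be large, and let $\chi$ run through the primitive characters whose conductor is a prime in $[R,2R]$. There are $\gg R^2/\log R$ of them, and $|\chi(n_0)|=1$ for each.

The function $\sum_na(n)\chi(n)n^{-s}=\Lambda(s,a,\chi)/G_\chi(s)$ is entire. It has polynomial growth in vertical strips, by \eqref{fe} and the Phragm\'en--Lindel\"of principle. Mellin inversion, a shift of the contour to $\Re s=-1$ and \eqref{fe} give
\begin{equation}\label{dual}
a(n_0)\chi(n_0)=\frac{\epsilon_\chi}{2\pi i}\int_{(2)}\tilde U(1-s)\frac{\overline{G_\chi(\bar s)}}{G_\chi(1-s)}\sum_{n\in\cN}\frac{\overline{a(n)\chi(n)}}{n^s}\dd s.
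\end{equation}
Fix $x_0$ with $\max(\frac14,\theta)<x_0<\frac12$. In the strip $x_0\le\Re s\le2$ the quotient in \eqref{dual} is holomorphic, and it is $\ll R^{4\Re s-2}(1+|s|)^{O(1)}$.

Split the sum over $n$ into blocks $Y\le n<2Y$ with $Y=1,2,4,\dots$. For the blocks with $Y\le R^4$ move the contour to $\Re s=x_0$. The classical large sieve \cite[Theorem 7.13]{iwanieckowalski} states that
$$\sum_{r\le2R}\ \sum_{\substack{\chi\bmod r\\ \text{primitive}}}\Big|\sum_{Y\le n<2Y}z_n\chi(n)\Big|^2\ll(R^2+Y)\sum_{Y\le n<2Y}|z_n|^2.$$
It gives
$$\bigg(\sum_\chi\Big|\sum_{Y\le n<2Y}\frac{\overline{a(n)\chi(n)}}{n^s}\Big|^2\bigg)^{1/2}\ll(R+Y^{1/2})\,Y^{\sigma-\Re s}.$$
We take the $\ell^2$-norm of \eqref{dual} over $\chi$. By Minkowski's inequality and the rapid decay of $\tilde U$,
$$\frac R{\sqrt{\log R}}\ll R^{4x_0-2}\sum_{Y\le R^4}(R+Y^{1/2})\,Y^{\sigma-x_0}+R^6\sum_{Y>R^4}Y^{\sigma-3/2}\ll R^{4x_0-1}+R^{4\sigma}.$$
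Both exponents on the right are less than $1$. This is a contradiction for large $R$.
\end{proof}

\end{document}
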